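# The classification of Rokhlin flows on finite classifiable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify Rokhlin flows up to cocycle conjugacy on all unital, simple, separable, nuclear, $\mathcal Z$-stable, stably finite C\*-algebras satisfying the UCT. The invariant consists of the Elliott invariant, the induced flow on traces, and a rotation class $K_1(A)\to H^1(\mathbb R,\operatorname{Aff}T(A))$. Nothing is assumed about real rank, the trace simplex, or how the flow moves traces. This answers Szabó's question whether Rokhlin flows on classifiable TAF algebras are classified by their rotation maps. It also settles the finite unital case of his broader classification question.

## 1. Introduction

Call a C\*-algebra *finite classifiable* if it is unital, simple, separable, nuclear and $\mathcal Z$-stable, satisfies the UCT, and has a tracial state.

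A *flow* $\alpha$ on $A$ is a point-norm continuous action of $\mathbb R$. An *$\alpha$-cocycle* is a continuous map $u:\mathbb R\to U(A)$ with $u_{s+t}=u_s\alpha_s(u_t)$. It defines a flow $\alpha^u_t=\operatorname{Ad}u_t\circ\alpha_t$. An isomorphism $\theta$ is a *cocycle conjugacy* from $\alpha$ to $\beta$ if $\theta\alpha\theta^{-1}=\beta^u$ for some $\beta$-cocycle $u$.

A flow $\alpha$ is *Rokhlin* if for every $p>0$ there is an approximately central sequence of unitaries $v_n\in A$ with
$$\max_{|t|\le1}\|\alpha_t(v_n)-e^{ipt}v_n\|\to0 .$$

### Previous results

Kishimoto introduced this property in [K1]. He showed in [K2] that on a unital simple A$\mathbb T$ algebra of real rank zero with unique trace, every homomorphism $K_1\to\mathbb R$ with dense range is the rotation map of a Rokhlin flow. Masuda and Tomatsu classified Rokhlin flows on von Neumann algebras [MT].

The best C\*-algebraic results I know are those of Szabó [S1]. He classified Rokhlin flows on separable nuclear $\mathcal O_\infty$-absorbing algebras and on classifiable $KK$-contractible algebras. Under two bounded-length hypotheses on $A$, he also reduced classification to approximate unitary equivalence of the orbit maps $A\to C([0,1],A)$. He noted that a uniqueness theorem was lacking even for irrational rotation algebras, and asked:

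1. Are Rokhlin flows on classifiable TAF algebras classified by their rotation maps?
2. How far does the classification extend to other classifiable algebras, either finite unital or stably projectionless with nontrivial K-theory?

The recent classification theorems [X1] and [X2] concern countable discrete groups and flows on the hyperfinite II$_1$ factor, respectively. They do not cover these questions.

### New results

Let $\Delta$ be the de la Harpe–Skandalis determinant of a path (see §2). For a flow $\alpha$ and a unitary $u\in M_k(A)$, put
$$R^\alpha_t(u)=\Delta\big(s\mapsto\alpha_s(u),\ s\text{ from }0\text{ to }t\big)\in\operatorname{Aff}T(A).$$
Write $(\alpha_t\cdot f)(\tau)=f(\tau\circ\alpha_t)$ and $\hat h(\tau)=\tau(h)$. The map $R^\alpha_t$ is a homomorphism in $u$, and
$$R^\alpha_{s+t}(u)=R^\alpha_s(u)+\alpha_s\cdot R^\alpha_t(u),\qquad R^\alpha_t(e^{ih})=\alpha_t\cdot\hat h-\hat h. \tag{1}$$
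Hence $R^\alpha$ induces a homomorphism
$$r_\alpha:K_1(A)\to H^1(\mathbb R,\operatorname{Aff}T(A)).$$
Here $H^1$ is the group of continuous cocycles modulo coboundaries, with no closure taken. If $\alpha$ fixes every trace, then $R_t^\alpha(u)=t\rho_\alpha([u])$, where $\rho_\alpha:K_1(A)\to\operatorname{Aff}T(A)$ is the usual rotation map, up to a factor $2\pi$.

**Theorem A.** Let $\alpha,\beta$ be Rokhlin flows on a finite classifiable algebra $A$. They are cocycle conjugate via an approximately inner automorphism if and only if $R^\alpha=R^\beta$.

**Theorem B.** Let $\alpha,\beta$ be Rokhlin flows on finite classifiable algebras $A_1,A_2$. Let $(\kappa_0,\kappa_1,\kappa_T)$ be an isomorphism of their Elliott invariants, with $\kappa_T:\operatorname{Aff}T(A_1)\to\operatorname{Aff}T(A_2)$. It is induced by a cocycle conjugacy if and only if $\kappa_T$ is equivariant and $(\kappa_T)_*\circ r_\alpha=r_\beta\circ\kappa_1$.

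**Corollary C.** Let $A$ be finite classifiable, and suppose that projections separate its traces. This holds if $A$ is TAF or has a unique trace. Two Rokhlin flows on $A$ are cocycle conjugate via an approximately inner automorphism if and only if their rotation maps agree.

On an irrational rotation algebra, $\alpha\mapsto\rho_\alpha(K_1(A))$ is a bijection from the cocycle conjugacy classes of Rokhlin flows onto the subgroups of $\mathbb R$ isomorphic to $\mathbb Z^2$.

Together with [S1], this classifies Rokhlin flows on all unital classifiable algebras. The stably projectionless part of Question 2 is not treated here.

### Method

The strategy has three steps. The first two are non-equivariant versions of steps used by Gardella, Hirshberg and Vaccaro [GHV], and the third resembles their use of model actions:

1. Solve the problem in the uniform tracial sequence algebra, using complemented partitions of unity.
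2. Cross the trace-kernel ideal using comparison.
3. Do the dynamics in a model that embeds equivariantly in the central sequence algebra.

They need bounded orbits on $T(A)$, which fails for any flow that moves a trace. We avoid this by making time a coordinate and running the first two steps in $C([0,1],A)$. In place of property (SI) we use the $KK$-theoretic lifting method of Schafhauser [Sch] and [CGSTW].

The central computation is that the trace-kernel ideal of the cone over $A$ has $K_0=0$, while its $K_1$ is a vector space of determinants. It yields a determinant criterion for shortening approximately central unitary paths. We then add *markings* to flows, which keep these determinants small throughout an Evans–Kishimoto intertwining. This removes both length hypotheses of [S1].

## 2. Tools

Traces are tracial states, extended to matrix algebras without normalization. For a continuous path $z$ of invertibles in $M_k(D)$, define $\Delta(z)\in\operatorname{Aff}T(D)$ by
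$$\Delta(z)(\tau)=\sum_i\operatorname{Im}\tau\big(\log (z(t_{i+1})z(t_i)^{-1})\big),$$
using any sufficiently fine partition. We write $\Delta(z;t)$ when the path runs from $0$ to $t$. For a path in a corner $eM_k(D)e$, we first add $1-e$. The following properties are standard [HS].

* **(D1)** $\Delta$ is invariant under homotopies fixing the endpoints. It is additive under concatenation, pointwise products and direct sums.
* **(D2)** For a self-adjoint path $h$ on $[s,t]$, we have $\Delta(e^{ih})=\widehat{h(t)}-\widehat{h(s)}$.
* **(D3)** If $\|z'z^{-1}-1\|\le\delta\le\frac12$ along the whole path, then $\|\Delta(z')-\Delta(z)\|\le4k\delta$.

Put $D_\infty=\ell^\infty(D)/c_0(D)$. Let $q:D_\infty\to D^\infty$ be the quotient by the sequences with $\sup_\tau\tau(d_n^*d_n)\to0$. A homomorphism is *full* if it sends every nonzero element to a full element. We use the following known results.

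**(T1)** [CETW, Theorem A, Propositions 2.1 and 2.5]. Let $D$ be unital, separable, nuclear and $\mathcal Z$-stable, with $T(D)\neq\emptyset$.

* The limit traces have dense convex hull in $T(D^\infty)$.
* For $C$ unital, separable and nuclear, unitary equivalence classes of unital homomorphisms $C\to D^\infty$ correspond bijectively to continuous affine maps $T(D^\infty)\to T(C)$.
* For a separable self-adjoint set $S\subset D^\infty$, every unitary in $D^\infty\cap S'$ is $e^{ih}$ with $h=h^*\in D^\infty\cap S'$ and $\|h\|\le\pi$.

This is where complemented partitions of unity enter.

**(T2)** [R, H]. Let $D$ be as in (T1) and $a,b\in D_+$. If $b$ is full and $\sup_\tau d_\tau(a)<\inf_\tau d_\tau(b)$, then $a\precsim b$. Also, $\mathcal Z$ contains a self-adjoint element with uniform distribution on $[-\pi,\pi]$.

**(T3)** [HR]. A separable C\*-algebra is stable if, for a dense set of positive elements $a$, it contains an $x$ with $x^*x=a$ and $x^2=0$.

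**(T4)** Let $C$ be separable and nuclear, and let $D$ be separable, stable and $\mathcal Z$-stable.

* A homomorphism $C\to M(D)$ whose forced unitization is full is absorbing. This is the Elliott–Kucerovsky theorem with Gabe's nonunital correction and the corona factorization property; see [CGSTW, §5].
* If $\psi$ is absorbing, every element of $KK(C,D)$ is the class of a Cuntz pair $(\varphi,\psi)$ [CGSTW, §5].
* If $(\varphi,\psi)$ is a Cuntz pair of absorbing maps with class $0$, then $\varphi$ and $\psi$ are approximately unitarily equivalent via unitaries in $1+D$. See [S2, Theorem A]; the $\mathcal Z$-stable case is due to Farah and Szabó.

**(T5)** [CGSTW, Theorems A and B, with Elliott's intertwining]. For finite classifiable algebras, every isomorphism of Elliott invariants lifts to an isomorphism of algebras. So does every isomorphism of the total invariants $\underline KT_u$.

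We use (T5) only to deduce Theorem B from Theorem A.

## 3. The trace-kernel ideal of the cone

From now on $A$ is finite classifiable. Put
$$B=C([0,1],A),\qquad I=C_0((0,1],A),$$
so that $A\subset B\subset B_\infty$. An element of $B_\infty$ that commutes with $A$ commutes with $B$.

For $f\in B$, regard $f(0)$ as a constant function. The map $f\mapsto f(0)$ is then an idempotent endomorphism of $B$, of $B_\infty$ and of $B^\infty$. Its kernels are $I$, $I_\infty$ and $Q=q(I_\infty)$, respectively. With $J=I_\infty\cap\ker q$, we have an extension
$$0\to J\to I_\infty\to Q\to0. \tag{2}$$

The extreme traces of $B$ have the form $\tau\circ\mathrm{ev}_x$. Let $V_0\subset\operatorname{Aff}T(B)$ consist of the functions vanishing at all $\tau\circ\mathrm{ev}_0$. Every $f\in V_0$ equals $\hat h$ for some $h\in I_{sa}$ with $\|h\|\le4\|f\|$. Indeed, [CP] gives $h'\in B_{sa}$ with $\hat h'=f$ and $\|h'\|\le 2\|f\|$, and we take $h=h'-h'(0)$.

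For a unitary $u\in M_k(B)$, let $\det u\in V_0$ be the determinant of the path $r\mapsto u(r\,\cdot)$, $r\in[0,1]$. Then $\det$ is a homomorphism, and
$$(\det u)(\tau\circ\mathrm{ev}_x)=\Delta(u;x)(\tau),\qquad \det e^{ih}=\hat h-\widehat{h(0)}. \tag{3}$$

Let $V$ be the real vector space of **all** sequences in $V_0$, bounded or not, modulo null sequences. By (D3), $\det$ induces homomorphisms $U(M_k(B_\infty))\to V$. These vanish on exponentials of elements of $M_k(J)$, so they induce
$$\det:K_1(J)\to V.$$

**Lemma 1.** For $a\in J_+$ there is $x\in J$ with $x^*x=a$ and $x^2=0$. Hence every separable subset of $J$ lies in a separable stable subalgebra of $J$.

*Proof.* Represent $a$ by positive elements $a_n\in B$. Choose positive numbers $\varepsilon_n\to0$ with $\delta_n=\sup_\tau\tau(a_n)/\varepsilon_n\to0$. The elements $a_n'=(a_n-\varepsilon_n)_+$ and $b_n=(\varepsilon_n-a_n)_+$ are orthogonal. They satisfy $d_\tau(a'_n)\le\delta_n$ and $d_\tau(b_n)\ge1-\delta_n$ for all $\tau$.

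For large $n$, the function $b_n$ vanishes nowhere, so it is full. By (T2), $a_n'\precsim b_n$. Choose $x_n$ with $\|x_n^*x_n-a_n'\|<1/n$ and $x_nx_n^*\in\overline{b_nBb_n}$. Then $x=(x_n)$ satisfies $x^*x=a$ and $ax=0$. Thus $x\in J$ and $x^2=0$.

For the last assertion, adjoin such elements in countably many stages and apply (T3). ∎

The *length* of a unitary in $1+M_k(I_\infty)$ is the infimum of the lengths of unitary paths in $1+M_k(I_\infty)$ joining it to $1$.

**Lemma 2.**

(a) A unitary $u\in1+M_k(Q)$ has a lift $y=e^{ih}e^{-ih(0)}\in 1+M_k(I_\infty)$, where $h\in M_k(B_\infty)_{sa}$ and $\|h\|\le\pi$.

(b) For each unitary $u\in1+M_k(I_\infty)$ there is a unitary $u'\in1+M_{3k}(J)$ such that $\det u'=\det u$ and $u'^*(u\oplus1_{2k})$ has length at most $4\pi$.

(c) A projection $p\in M_k(B_\infty)$ with $p(0)\in M_k(\mathbb C)$ is conjugate to $p(0)$ by a unitary in $1+M_k(I_\infty)$.

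*Proof.* (a) By (T1), $u=q(e^{ih})$ with $\|h\|\le\pi$. Also $q(e^{ih(0)})=u(0)=1$. Note that the path $e^{irh}e^{-irh(0)}$ shows that $y$ has length at most $2\pi$.

(b) Let $y$ be the lift of $q(u)$ from (a). Let $h'\in I_\infty$ be the sum of the diagonal entries of $h-h(0)$. Then $\det y=\hat h'$ and $\|h'\|\le2\pi k$.

Apply (T1) with $C=\mathbb C^2$. It gives a projection $p\in M_{2k}(B^\infty)$ with $\tau(p)=k+\tau(q(h'))/2\pi$ for all $\tau\in T(B^\infty)$. Lift $p$ to a positive contraction $b$, and put $y'=e^{2\pi ib}e^{-2\pi ib(0)}$. Then $y'\in1+M_{2k}(J)$, its length is at most $4\pi$, and $\det y'=\hat h'$ by (3). Take $u'=uy^*\oplus y'$.

(c) Lift $p$ to projections $p_n\in p(0)+M_k(I)$. Each $p_n$ is a path of projections starting at $p(0)$. It is therefore implemented by a unitary path starting at $1$. ∎

**Proposition 3.** $K_0(J)=0$, and $\det:K_1(J)\to V$ is an isomorphism.

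*Proof.* Lemma 2(a) and (c) give $K_1(Q)=0$ and $K_0(I_\infty)=0$. Hence $K_0(J)=0$ by (2).

Every element of $V$ is the determinant of a unitary $(e^{ih_n})_n$ with $h_n\in I_{sa}$. Thus Lemma 2(b) gives surjectivity. We prove injectivity in four steps.

*Step 1: $\det$ is injective on the kernel of $K_1(J)\to K_1(I_\infty)$.*

An element of this kernel is the image under the exponential map of some $[p]-[p_0]\in K_0(Q)$, where $p_0$ is the scalar part of $p$. It is represented by $e^{2\pi ib}$, with $b\in p_0+M_k(I_\infty)$ a self-adjoint lift of $p$. Its determinant is $2\pi(\hat b-\hat p_0)$.

If this vanishes, $p$ and $p_0$ agree on limit traces. By (T1) they are unitarily equivalent over $B^\infty$. The map $K_0(Q)\to K_0(B^\infty)$ is injective because evaluation at $0$ splits. So $[p]-[p_0]=0$.

*Step 2: a unitary in $1+M_l(J)$ with trivial class in $K_1(J)$ has length less than $7$.*

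We use a familiar diagonal trick (compare [P]). By Lemma 1 we may work in a stable subalgebra $D\otimes\mathcal K\subset M_l(J)$ in which the class vanishes. After an arbitrarily small perturbation, the unitary is some $w\in1+M_N(D)$ connected to $1$ there.

Choose $1=w_0,\dots,w_r=w$ along a path, with arbitrarily small steps. Then $w\oplus1=XY^*$, where
$$X=\operatorname{diag}(w_r,w_{r-1}^*,w_{r-1},\dots,w_0^*,w_0),\qquad Y=\operatorname{diag}(1,w_{r-1}^*,w_{r-1},\dots,w_0^*,w_0).$$
The unitary $X$ is arbitrarily close to $X'=\operatorname{diag}(w_{r-1},w_{r-1}^*,\dots,w_0,w_0^*,1)$. The usual rotation joins each block $g\oplus g^*$ to $1$ with length at most $\pi$. So $X'$ and $Y$ each have length at most $\pi$, which proves the step.

*Step 3: if $v\in1+M_k(I)$ is unitary and $\det v=0$, then $v\oplus1_{2k}$ is a product of $41$ exponentials $e^{ih}$ with $h\in M_{3k}(I)_{sa}$ and $\|h\|\le1$.*

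Regard $v$ as a constant sequence and take $v'$ from Lemma 2(b). Since $I$ is contractible, $v$ is trivial in $K_1(I_\infty)$, and hence so is $v'$. Step 1 gives $[v']=0$ in $K_1(J)$.

By Step 2, $v\oplus1$ has length less than $7+4\pi<20$. It is therefore a product of $40$ exponentials of self-adjoint contractions in $M_{3k}(I_\infty)$. Take a late term of representing sequences, and absorb the error in one more exponential.

*Step 4.* Let $u\in1+M_k(J)$ be unitary with $\det u=0$. Represent it by unitaries $u_n\in1+M_k(I)$. After multiplying them by exponentials tending to $1$, we may assume $\det u_n=0$ for all $n$.

Step 3, applied to each $u_n$, shows that $u\oplus 1$ is a product of $41$ exponentials over $I_\infty$. So $u$ is trivial in $K_1(I_\infty)$, and Step 1 gives $[u]=0$ in $K_1(J)$. ∎

## 4. Homomorphisms and central paths

**Theorem 4.** Let $C$ be unital, separable and nuclear, and satisfy the UCT. Let $\psi:C\to B_\infty$ be unital and full.

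(i) Let $\varphi:C\to B_\infty$ be unital and full. Suppose that $\mathrm{ev}_0\varphi=\mathrm{ev}_0\psi$, and that $\det\varphi(u)=\det\psi(u)$ for all unitaries $u$ in matrix algebras over $C$. Then $\operatorname{Ad}w\circ\varphi=\psi$ for some unitary $w\in1+I_\infty$.

(ii) For every homomorphism $\mu:K_1(C)\to V$ there is a unital homomorphism $\varphi:C\to B_\infty$ with $\mathrm{ev}_0\varphi=\mathrm{ev}_0\psi$ and
$$\det\varphi(u)-\det\psi(u)=\mu([u])\quad\text{for all such }u.$$

*Proof.* We begin with a separability reduction. Given finitely many unital full maps $C\to B_\infty$ and a countable subset of $V$, there is a separable unital subalgebra $E\subset B_\infty$ with the following properties:

* $E$ contains the images of the maps, and they are full as maps into $E$;
* $J_E=E\cap J$ is nonzero, stable and $\mathcal Z$-stable;
* $K_0(J_E)=0$, and $\det$ identifies $K_1(J_E)$ with a divisible subgroup of $V$ containing the given subset.

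Build $E$ as the closure of an increasing union of separable algebras $E_n$. Let $E_1$ contain the images, a nonzero element of $J$, and representatives of the prescribed $K_1$-classes. Let it also contain witnesses of fullness for the images of all nonzero $(c-\varepsilon)_+$, with $\varepsilon>0$ rational and $c$ in a countable dense subset of $C_+$.

To pass from $E_n$ to $E_{n+1}$, adjoin:

* a unital copy of $\mathcal Z$ commuting with $E_n$, which exists because $B$ is $\mathcal Z$-stable;
* the elements given by Lemma 1 for a countable dense subset of $(E_n\cap J)_+$;
* elements of $J$ that kill $K_0(E_n\cap J)$ and the kernel of $\det$ on $K_1(E_n\cap J)$, and that divide every class in $K_1(E_n\cap J)$ by every positive integer.

The last choice is possible by Proposition 3. The algebra $E$, and hence its ideal $J_E$, is $\mathcal Z$-stable [TW]. The other properties follow from (T3) and continuity of K-theory.

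The UCT now gives
$$KK(C,J_E)\cong\operatorname{Hom}(K_1(C),K_1(J_E)). \tag{4}$$
Let $\lambda:M_2(E)\to M(M_2(J_E))$ be the canonical map. For each of our full maps $\chi$, the forced unitization of $\lambda\circ(\chi\oplus0)$ is full. By (T4), $\lambda\circ(\chi\oplus0)$ is absorbing.

(i) Apply the determinant hypothesis to $u=e^{ih}$. By (3), $\varphi$ and $\psi$ agree on limit traces. So (T1) gives a unitary $v\in B^\infty$ with $\operatorname{Ad}v\circ q\varphi=q\psi$.

We arrange that $v(0)=1$. The unitary $v(0)\in A^\infty$ commutes with $\mathrm{ev}_0q\varphi(C)$. By (T1) it equals $e^{ih}$, where $h=(h_n)$ is self-adjoint and lies in the same commutant. Take a dense sequence $c_i$ in $C$ and representatives $(b_{i,n})_n$ of $\varphi(c_i)$. Choose continuous $f_n:[0,1]\to[0,1]$ with $f_n(0)=1$ and support so small that
$$\|f_n\cdot(b_{i,n}-b_{i,n}(0))\|<1/n\qquad(i\le n).$$
Then $h'=(f_nh_n)\in B^\infty$ commutes with $q\varphi(C)$, and $h'(0)=h$. Replace $v$ by $ve^{-ih'}$.

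Lift $v$ by Lemma 2(a) and conjugate $\varphi$ by the lift. This preserves the hypotheses, and now $\varphi-\psi$ takes values in $J$.

Choose $E$ for $\varphi$ and $\psi$. The Cuntz pair $(\lambda(\varphi\oplus0),\lambda(\psi\oplus0))$ induces the map $[u]\mapsto[\varphi(u)\psi(u)^*]$ on $K_1$. This map is zero because the determinants agree. By (4), the pair has class zero.

By (T4), its two maps are approximately unitarily equivalent via unitaries in $1+M_2(J_E)$. All the differences involved lie in $M_2(J_E)$, where $\lambda$ is isometric. So the same holds for $\varphi\oplus0$ and $\psi\oplus0$. A diagonal argument gives a single unitary in $1+M_2(I_\infty)$ conjugating $\varphi\oplus0$ to $\psi\oplus0$. It commutes with $1\oplus0$, and its upper left corner is the required $w$.

(ii) Choose $E$ for $\psi$ and the range of $\mu$. By (4) and (T4), $\mu$ is induced by a Cuntz pair $(\Phi,\lambda(\psi\oplus0))$. Put
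$$\varphi'(c)=(\psi(c)\oplus0)+\big(\Phi(c)-\lambda(\psi(c)\oplus0)\big)\in M_2(E).$$
This is a homomorphism, as one checks after applying the injective map $(\lambda,\text{quotient by }M_2(J_E))$.

By Lemma 2(c), a unitary in $1+M_2(I_\infty)$ conjugates $\varphi'(1)$ to $1\oplus0$. It conjugates $\varphi'$ to $\varphi\oplus0$ with $\varphi$ unital. This conjugation changes neither determinants nor values at $0$, so $\varphi$ has the required properties. ∎

Let $\mathcal P$ be the group of unitaries in $1+I_\infty$ that commute with $A$. Its elements are sequences of approximately central unitary paths starting at $1$, with no bound on their lengths. For $z\in\mathcal P$ and a projection $e\in M_k(A)$, put
$$d_z(e)=\det(ez+1-e)\in V.$$

**Corollary 5.** Each $d_z$ defines a homomorphism $K_0(A)\to V$, and every homomorphism arises in this way. If $d_z=0$, then $z=e^{ih'}e^{ih''}$ with self-adjoint $h',h''\in B_\infty\cap A'$ of norm at most $\pi$.

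*Proof.* Let $C=A\otimes C(\mathbb T)$, and let $\zeta$ be the generator of $C(\mathbb T)$. Then $K_1(C)=K_1(A)\oplus K_0(A)$, where $[e]\in K_0(A)$ corresponds to $[e\otimes\zeta+1-e]$.

Given $z\in\mathcal P$, take a unital copy of $\mathcal Z$ in $B_\infty$ commuting with $A$ and $z$. Let $g=e^{ih}$, with $h\in\mathcal Z$ uniformly distributed on $[-\pi,\pi]$. Define
$$\psi(a\otimes\zeta^m)=ag^m,\qquad\varphi(a\otimes\zeta^m)=a(zg)^m.$$
Both maps factor through $C(\mathbb T,A\otimes\mathcal Z)$, with the circle variable sent to $z$. Both are injective in each fibre, and the fibres are simple. Hence both maps are full.

Every trace on $C(\mathbb T,A)\otimes\mathcal Z$ is a product trace, and $g^m$ has trace zero for $m\ne0$. So $\varphi$ and $\psi$ agree on traces. They also agree at $0$. By (3), the map $u\mapsto\det\varphi(u)-\det\psi(u)$ vanishes on exponentials. It therefore factors through $K_1(C)$, where it equals $0\oplus d_z$. This shows that $d_z$ is a homomorphism.

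If $d_z=0$, Theorem 4(i) gives a unitary $w$ commuting with $A$ such that $wgw^*=zg$. Thus $z=e^{iwhw^*}e^{-ih}$.

Finally, let $d:K_0(A)\to V$ be any homomorphism. Apply Theorem 4(ii) to $\psi$ and $\mu=0\oplus d$, obtaining a map $\chi$. By Theorem 4(i) for the simple algebra $A$, we may conjugate $\chi$ by a unitary in $1+I_\infty$ so that it restricts to the inclusion on $A$. Then $z=\chi(1\otimes\zeta)g^*$ lies in $\mathcal P$, and $d_z=d$. ∎

## 5. Marked flows

Let $\alpha$ be a flow and $e\in M_k(A)$ a projection. A *transport* of $e$ is a continuous map $\xi:\mathbb R\to M_k(A)$ with
$$\xi_0=e,\qquad\xi_t^*\xi_t=e,\qquad\xi_t\xi_t^*=\alpha_t(e),\qquad\xi_{s+t}=\alpha_s(\xi_t)\xi_s .$$

Transports exist, by an observation of Connes. Write $e=wfw^*$, where $w$ is unitary and $f$ is a projection in the domain of the generator $\delta$ of $\alpha$. The cocycle $y$ with derivative $[f,\delta(f)]$ at $0$ satisfies $y_t\alpha_t(f)y_t^*=f$. Then $\xi_t=\alpha_t(w)y_t^*w^*e$ is a transport.

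Fix countably many projections $e_j$ over $A$ whose classes form a basis of $K_0(A)\otimes\mathbb Q$. Since $V$ is a vector space, a homomorphism $K_0(A)\to V$ is determined by its values on the $[e_j]$, and these values can be chosen freely.

A *marked flow* $\boldsymbol\alpha=(\alpha,(\xi^j))$ is a flow together with a transport of each $e_j$. An $\alpha$-cocycle $u$ gives the marked flow $\boldsymbol\alpha^u=(\alpha^u,(u\xi^j))$.

Fix a dense sequence $(a_i)$ in $A$. For $\boldsymbol\beta=(\beta,(\eta^j))$ and $m\geq 1$, let $N_m(\boldsymbol\beta)$ be the set of marked flows $(\alpha,(\xi^j))$ such that, for all $|t|\le m$ and $i,j\le m$,
$$\|\alpha_t(a_i)-\beta_t(a_i)\|<\tfrac1m,\qquad\|\alpha_t(e_j)-\beta_t(e_j)\|<\tfrac1m,\qquad\|\Delta(\eta^{j*}\xi^j;t)\|<\tfrac1m. \tag{5}$$
The second inequality makes $\eta_t^{j*}\xi_t^j$ invertible in the corner of $e_j$, so the third makes sense. Write $\boldsymbol\alpha_n\to\boldsymbol\beta$ if the sequence is eventually in every $N_m(\boldsymbol\beta)$.

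**Lemma 6.** If $\boldsymbol\alpha\in N_m(\boldsymbol\beta)$ and $\boldsymbol\alpha_n\to\boldsymbol\alpha$, then eventually $\boldsymbol\alpha_n\in N_m(\boldsymbol\beta)$.

*Proof.* By compactness, the inequalities (5) for $\boldsymbol\alpha$ hold with a uniform margin. The first two therefore persist. For the third, drop the index $j$. We have $\eta^*\xi_n-(\eta^*\xi)(\xi^*\xi_n)\to0$ uniformly on $[-m,m]$. Now apply (D1) and (D3). ∎

Our model is $S_T=C(\mathbb R/T\mathbb Z,A)$ with the flow $\bar\alpha_t(f)(x)=\alpha_t(f(x-t))$. If $\alpha$ is Rokhlin, there are asymptotically multiplicative unital completely positive maps $\pi_l:S_T\to A$ such that
$$\pi_l(a)\to a\quad(a\in A),\qquad\pi_l(\bar\alpha_t(f))-\alpha_t(\pi_l(f))\to0\quad(f\in S_T), \tag{6}$$
uniformly for bounded $t$.

To obtain them, map $e^{-2\pi ix/T}$ to a Rokhlin sequence with $p=2\pi/T$. Lift the resulting homomorphism $S_T\to A_\infty$ by the Choi–Effros theorem. Then (6) holds on trigonometric polynomials, and so everywhere.

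**Proposition 7 (approximation).** Let $\boldsymbol\alpha=(\alpha,(\xi^j))$ and $\boldsymbol\beta=(\beta,(\eta^j))$ be marked flows, with $\alpha$ Rokhlin and $R^\alpha=R^\beta$. Then there are $\alpha$-cocycles $u^n$ with $\boldsymbol\alpha^{u^n}\to\boldsymbol\beta$.

*Proof.* In Steps 1–3, the symbol $\approx$ means that the difference tends to $0$ as $n\to\infty$, uniformly for the real variables in bounded sets.

*Step 1: an intertwining path.* Consider the unital maps $A\to B$ given by $a\mapsto(\alpha_x(a))_x$ and $a\mapsto(\beta_x(a))_x$. They are full and agree at $0$. Their determinants agree because $R^\alpha=R^\beta$. Theorem 4(i) gives a unitary $w=(w_n)\in1+I_\infty$ with
$$\operatorname{Ad}w_n(x)\circ\alpha_x(a)\approx\beta_x(a)\qquad(a\in A,\ x\in[0,1]). \tag{7}$$

The element $\eta^{j*}w\xi^j$ is a unitary in the corner of $e_j$ over $B_\infty$. Replacing $w$ by $wz$, with $z\in\mathcal P$, preserves (7) and adds $d_z(e_j)$ to the determinant of this unitary. By Corollary 5 we can make all these determinants zero at once. We choose the $w_n$ to be unitary paths with $w_n(0)=1$.

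*Step 2: extension to $\mathbb R$.* Work in the group $U(A)\rtimes_\alpha\mathbb R$, with product $(v,s)(v',t)=(v\alpha_s(v'),s+t)$. It acts on $A$ by $(v,s)\mapsto\operatorname{Ad}v\circ\alpha_s$.

Put $g_n(x)=(w_n(x),x)$ on $[0,1]$. Extend $g_n$, and with it $w_n$, continuously to $\mathbb R$ by
$$g_n(x+k)=g_n(x)g_n(1)^k\qquad(k\in\mathbb Z).$$
Since $\operatorname{Aut}(A)$ is a topological group, (7) now holds for $x\in\mathbb R$.

Fix $j$ and drop it from the notation. Put
$$c(v,t)=\eta_t^*v\xi_t,\qquad c_n(x)=c(g_n(x)),\qquad D_n(x)=\Delta(c_n;x).$$
The elements $c_n(x)$ are asymptotically unitary in the corner of $e$. By Step 1, $D_n\approx0$ on $[0,1]$.

Let $\tilde\alpha_s(b)=\xi_s^*\alpha_s(b)\xi_s$, which is a flow on that corner. By (7), $\beta_s(\eta_t^*)w_n(s)\approx w_n(s)\alpha_s(\eta_t^*)$. The transport identities then give
$$c\big(g_n(s)(v,t)\big)=\eta_s^*\beta_s(\eta_t^*)w_n(s)\alpha_s(v\xi_t)\xi_s\approx c(g_n(s))\,\tilde\alpha_s(c(v,t)), \tag{8}$$
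uniformly in the unitary $v$. The same formula holds with $w_n(s)$ replaced by any family of unitaries satisfying (7) uniformly.

On a fixed rectangle centred at the origin, and for large $n$, the map $(s,x)\mapsto\tilde\alpha_s(c_n(x))$ has invertible values. It is constant on the line $x=0$. Homotopy invariance therefore gives:

(∗) Its determinant along any path in the rectangle is the increment of $\alpha_s\cdot D_n(x)$ along that path.

By (8), $c_n(x+k)\approx c_n(x)\tilde\alpha_x(c_n(k))$. Taking determinants and using (∗), we get
$$D_n(x+k)\approx D_n(x)+\alpha_x\cdot D_n(k)\qquad(x\in[0,1]).$$
Put $x=1$ and induct in both directions from $k=0$. This gives $D_n(k)\to0$ for every $k\in\mathbb Z$. Hence $D_n\approx0$ on $\mathbb R$.

*Step 3: a cocycle in the model.* Define $U_{n,t}(x)$ by
$$(U_{n,t}(x),t)=g_n(x)g_n(x-t)^{-1}.$$
This is $1$-periodic in $x$, and $U_{n,s+t}(x)=U_{n,s}(x)\alpha_s(U_{n,t}(x-s))$. So $U_n$ is an exact $\bar\alpha$-cocycle in $S_1$. By (7),
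$$\operatorname{Ad}U_{n,t}(x)\circ\alpha_t(a)\approx\beta_t(a).$$

Apply (8) to the product $g_n(x)=(U_{n,t}(x),t)\,g_n(x-t)$. It gives
$$c_n(x)\approx\big(\eta_t^*U_{n,t}(x)\xi_t\big)\,\tilde\alpha_t(c_n(x-t)).$$
The left side is constant in $t$. So (∗) yields
$$\Delta\big(\eta^*U_n(x)\xi;t\big)\approx D_n(x)-\alpha_t\cdot D_n(x-t)\approx0 .$$

*Step 4: transfer to $A$.* Fix $m$, and take $U=U_n$ with $n$ large. For every $x$, the three quantities in (5), formed with $\operatorname{Ad}U_t(x)\circ\alpha_t$ and $U_t(x)\xi^j_t$, are less than $1/2m$.

We may assume that $U$ is smooth in $t$. To see this, let $y_0=\int f(t)U_t\,dt$, where $f$ is a smooth probability density supported near $0$. Let $y$ be the unitary part of $y_0$. The path $s\mapsto U_s\bar\alpha_s(y_0)=\int f(t-s)U_t\,dt$ is smooth, and so is its unitary part $U_s\bar\alpha_s(y)$. Thus $y^*U_s\bar\alpha_s(y)$ is a smooth cocycle, uniformly as close to $U$ as we wish.

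Let $iH$ be the derivative of $U$ at $0$. Let $u^l$ be the $\alpha$-cocycle with derivative $i\pi_l(H)$ at $0$. Comparing Dyson series and using (6), we get $u^l_t-\pi_l(U_t)\to0$ uniformly for bounded $t$. So the first two inequalities in (5) hold for $\boldsymbol\alpha^{u^l}$ when $l$ is large.

Suppose the third fails for infinitely many $l$, at times $t_l$ and traces $\tau_l$. Pass to a subsequence on which $j$ is fixed, $t_l\to t$, and $\tau_l\circ\pi_l$ converges to a state $\sigma$ of $S_1$. This state is a trace. Computing with one fine partition gives
$$\Delta(\eta^*u^l\xi;t_l)(\tau_l)\to\Delta(\eta^*U\xi;t)(\sigma).$$
The extreme traces of $S_1$ factor through point evaluations, so the limit has modulus at most $1/2m$. This is a contradiction. Hence $\boldsymbol\alpha^{u^l}\in N_m(\boldsymbol\beta)$ for large $l$. ∎

The next proof combines Corollary 5 with Kishimoto's loop construction [K1].

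**Proposition 8 (cohomology vanishing).** Let $\boldsymbol\alpha$ be a marked Rokhlin flow, $F\subset A$ a finite set, and $\varepsilon>0$. There is $m$ with the following property. For every $\alpha$-cocycle $u$ with $\boldsymbol\alpha^u\in N_m(\boldsymbol\alpha)$, there is a unitary $v\in A$ such that
$$\max_{|t|\le1}\|u_t\alpha_t(v)-v\|<\varepsilon,\qquad\max_{a\in F}\|[v,a]\|<\varepsilon .$$

*Proof.* It suffices to show that, if $\boldsymbol\alpha^{u^n}\to\boldsymbol\alpha$, then such a $v$ exists for all large $n$. Fix $T>7/\varepsilon$ and put $z_n(x)=u^n_{Tx}$ for $x\in[0,1]$.

We have $\|[u_t^n,a]\|=\|(\alpha^{u^n}_t-\alpha_t)(\alpha_{-t}(a))\|\to0$ uniformly on $[0,T]$. So $z=(z_n)$ lies in $\mathcal P$. Since $z$ commutes with $B$, we have $\xi^{j*}_{T\cdot}\,z\,\xi^j_{T\cdot}=e_jz$. The third condition in (5) therefore gives $d_z(e_j)=0$ for all $j$. Thus $d_z=0$.

Apply Corollary 5 and evaluate at $1$. It follows that $u^n_T$ is joined to $1$ by unitary paths of length at most $2\pi+o(1)$, which are uniformly approximately central. For large $n$ we thus obtain uniformly approximately central, $(7/T)$-Lipschitz paths $y_n:[0,T]\to U(A)$ with
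$$y_n(0)=1,\qquad y_n(T)=\alpha_{-T}(u_T^{n})^*.$$

Drop the index $n$ and put $W(x)=u_x\alpha_x(y(x))$ for $x\in[0,T]$. Then $W(0)=W(T)=1$, so $W$ is a unitary in $S_T$. For large $n$ it satisfies $\|[W,a]\|<\varepsilon$ for all $a\in F$.

Define $Y(x)=\alpha_{-x}(u_x^*W(x))$ for $x\in\mathbb R$. For $x\in[0,T]$ and $k\in\mathbb Z$, the cocycle identity gives
$$Y(x+kT)=\alpha_{-kT}(u_{kT}^*y(x)).$$
So $Y$ is $(7/T)$-Lipschitz on $\mathbb R$. Moreover,
$$\big(u_t\bar\alpha_t(W)-W\big)(x)=u_x\alpha_x\big(Y(x-t)-Y(x)\big).$$
Hence $\|u_t\bar\alpha_t(W)-W\|\le7/T<\varepsilon$ for $|t|\le1$. By (6), the unitary part of $\pi_l(W)$ is the required $v$ when $l$ is large. ∎

## 6. Proofs of the main results

### Proof of Theorem A

By (D1), a cocycle perturbation does not change $R^\alpha$. An approximately inner automorphism $\theta$ fixes all traces, so $R_t^{\theta\alpha\theta^{-1}}(u)=R_t^\alpha(\theta^{-1}(u))$. This equals $R^\alpha_t(u)$, because $R_t^\alpha$ is a norm-continuous homomorphism into an abelian group. This proves necessity.

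For sufficiency we use the intertwining method of Evans and Kishimoto [EK]. Mark $\alpha$ and $\beta$ arbitrarily. Cocycle perturbations preserve both $R$ and the Rokhlin property, so Propositions 7 and 8 apply to every flow below.

We construct marked flows $\boldsymbol\gamma^n$, $\gamma^n$-cocycles $u^n$, unitaries $v_n$ and $w_n$, and integers $m_n>n$, such that
$$\boldsymbol\gamma^{n+2}=(\boldsymbol\gamma^n)^{u^n},\qquad\boldsymbol\gamma^{n+1},\boldsymbol\gamma^{n+2}\in N_{m_n}(\boldsymbol\gamma^n),\qquad w_{n+2}=v_nw_n .$$
Once $\boldsymbol\gamma^n$ and $w_n$ are known, we take $m_n$ from Proposition 8 for $\boldsymbol\gamma^n$, with $\varepsilon=2^{-n}$ and
$$F_n=\{a_i,\ w_na_iw_n^*:i\le n\}.$$

Start with $\boldsymbol\gamma^0=\boldsymbol\alpha$ and $w_0=w_1=1$. By Proposition 7, choose a perturbation $\boldsymbol\gamma^1$ of $\boldsymbol\beta$ in $N_{m_0}(\boldsymbol\gamma^0)$.

Suppose $\boldsymbol\gamma^{n+1}\in N_{m_n}(\boldsymbol\gamma^n)$, $w_{n+1}$ and $m_{n+1}$ have been chosen. Proposition 7 and Lemma 6 give a cocycle $u^n$ with
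$$\boldsymbol\gamma^{n+2}:=(\boldsymbol\gamma^n)^{u^n}\in N_{m_{n+1}}(\boldsymbol\gamma^{n+1})\cap N_{m_n}(\boldsymbol\gamma^n).$$
Proposition 8 then gives $v_n$ with
$$\max_{|t|\le1}\|v_n^*u^n_t\gamma^n_t(v_n)-1\|<2^{-n},\qquad\max_{a\in F_n}\|[v_n,a]\|<2^{-n}. \tag{9}$$
This completes the induction.

Fix $\iota\in\{0,1\}$ and let $n$ run through the integers of parity $\iota$. By the second estimate in (9), both $\operatorname{Ad}w_n$ and $\operatorname{Ad}w_n^*$ converge pointwise. So $\operatorname{Ad}w_n$ converges to an approximately inner automorphism $\theta_\iota$.

Write $\gamma^n=(\gamma^\iota)^{W^n}$, where $W^\iota=1$ and $W^{n+2}=u^nW^n$. Put $X^n_t=w_n^*W^n_t\gamma_t^\iota(w_n)$. This is a $\gamma^\iota$-cocycle, and
$$\gamma^n_t=\operatorname{Ad}w_n\circ(\gamma^\iota)^{X^n}_t\circ\operatorname{Ad}w_n^*,\qquad X_t^{n+2}=w_n^*\big(v_n^*u_t^n\gamma^n_t(v_n)\big)w_n\,X^n_t .$$
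By (9), the cocycles $X^n$ converge uniformly on $[-1,1]$. By the cocycle identity, they converge uniformly on bounded sets to a cocycle $X^{(\iota)}$.

Since $\gamma^{n+1}\in N_{m_n}(\boldsymbol\gamma^n)$ with $m_n\to\infty$, the even and odd limits agree:
$$\theta_0\,\alpha^{X^{(0)}}\theta_0^{-1}=\theta_1\,(\gamma^1)^{X^{(1)}}\theta_1^{-1}.$$
As $\gamma^1$ is a perturbation of $\beta$, the approximately inner automorphism $\theta_1^{-1}\theta_0$ is a cocycle conjugacy from $\alpha$ to $\beta$. ∎

### Proof of Theorem B

Necessity follows from naturality and the invariance of $R$ under cocycle perturbation.

For sufficiency, lift $\kappa$ by (T5). We may then assume that $A_1=A_2=A$, that $\kappa$ is the identity, that $\alpha$ and $\beta$ act identically on traces, and that $r_\alpha=r_\beta$.

By (1), $R^\beta-R^\alpha$ is a homomorphism from $K_1(A)$ to the vector space of coboundaries. Choose a linear section of the coboundary map. This gives a homomorphism $\nu:K_1(A)\to\operatorname{Aff}T(A)$ with
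$$R^\beta_t(u)-R^\alpha_t(u)=\alpha_t\cdot\nu([u])-\nu([u]).$$

The invariant $\underline KT_u(A)$ consists of total K-theory, $\operatorname{Aff}T(A)$, and the Hausdorffized algebraic $K_1$-group $\overline K_1^{\rm alg}(A)$. The structure maps involving the last group are as follows [CGSTW].

* The Thomsen map, normalized here by $\operatorname{Th}(\hat h)=[e^{ih}]$. Its kernel $L$ is the closure of $2\pi$ times the image of $K_0(A)$ in $\operatorname{Aff}T(A)$.
* The canonical map $\mathrm{can}:\overline K_1^{\rm alg}(A)\to K_1(A)$. It satisfies $\mathrm{can}\circ\operatorname{Th}=0$.
* The maps $\zeta^{(n)}:K_0(A;\mathbb Z/n)\to\overline K_1^{\rm alg}(A)$. The composite $\mathrm{can}\circ\zeta^{(n)}$ is the Bockstein map, so its range is torsion.

Since $\nu$ vanishes on torsion, the map $\mathrm{id}+\operatorname{Th}\circ\nu\circ\mathrm{can}$, together with the identity on the other components, respects all these structure maps. It is an automorphism of $\underline KT_u(A)$, with inverse given by $-\nu$. By (T5) it lifts to an automorphism $\sigma$ of $A$, which is trivial on the Elliott invariant.

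For a unitary $u$ over $A$, after enlarging matrices, we have
$$\sigma(u)u^*=e^{ih_1}\cdots e^{ih_r}\quad\text{with}\quad\sum_i\hat h_i\in\nu([u])+L.$$
Flows act trivially on $K_0$, so they fix $L$ pointwise. Using (1), we get
$$R_t^{\sigma^{-1}\alpha\sigma}(u)=R^\alpha_t(\sigma(u))=R_t^\alpha(u)+\alpha_t\cdot\nu([u])-\nu([u])=R^\beta_t(u).$$
Theorem A now applies to $\sigma^{-1}\alpha\sigma$ and $\beta$. The resulting cocycle conjugacy from $\alpha$ to $\beta$ is trivial on the Elliott invariant, as required. ∎

### Proof of Corollary C

A flow acts trivially on $K_0$. If projections separate traces, it therefore fixes every trace, and $R^\alpha_t=t\rho_\alpha$. The first assertion follows from Theorem A.

An irrational rotation algebra is a simple A$\mathbb T$ algebra of real rank zero, with unique trace and $K_1=\mathbb Z^2$ [EE]. For Rokhlin unitaries $v_n$ of frequency $p$, (D3) gives $\rho_\alpha([v_n])\to p$. So $\rho_\alpha$ has dense range, and it is therefore injective on $\mathbb Z^2$.

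Two injective maps $\mathbb Z^2\to\mathbb R$ have the same range exactly when they differ by an automorphism of $\mathbb Z^2$. By Theorem B, the range is a complete invariant. Every subgroup of $\mathbb R$ isomorphic to $\mathbb Z^2$ is dense, so it occurs by Kishimoto's existence theorem [K2] quoted in §1. ∎

## References

[CETW] J. Castillejos, S. Evington, A. Tikuisis, S. White, *Classifying maps into uniform tracial sequence algebras*, arXiv:2006.04485.

[CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras*, arXiv:2307.06480.

[CP] J. Cuntz, G. K. Pedersen, *Equivalence and traces on C\*-algebras*, J. Funct. Anal. 33 (1979).

[EE] G. A. Elliott, D. E. Evans, *The structure of the irrational rotation C\*-algebra*, Ann. of Math. 138 (1993).

[EK] D. E. Evans, A. Kishimoto, *Trace scaling automorphisms of certain stable AF algebras*, Hokkaido Math. J. 26 (1997).

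[GHV] E. Gardella, I. Hirshberg, A. Vaccaro, *Strongly outer actions of amenable groups on $\mathcal Z$-stable nuclear C\*-algebras*, J. Math. Pures Appl. 162 (2022).

[H] U. Haagerup, *Quasitraces on exact C\*-algebras are traces*, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

[HR] J. Hjelmborg, M. Rørdam, *On stability of C\*-algebras*, J. Funct. Anal. 155 (1998).

[HS] P. de la Harpe, G. Skandalis, *Déterminant associé à une trace sur une algèbre de Banach*, Ann. Inst. Fourier 34 (1984).

[K1] A. Kishimoto, *A Rohlin property for one-parameter automorphism groups*, Comm. Math. Phys. 179 (1996).

[K2] A. Kishimoto, *Unbounded derivations in AT algebras*, J. Funct. Anal. 160 (1998).

[MT] T. Masuda, R. Tomatsu, *Rohlin flows on von Neumann algebras*, Mem. Amer. Math. Soc. 244 (2016).

[P] N. C. Phillips, *Real rank and exponential length of tensor products with $\mathcal O_\infty$*, J. Operator Theory 47 (2002).

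[R] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).

[S1] G. Szabó, *The classification of Rokhlin flows on C\*-algebras*, Comm. Math. Phys. 382 (2021); arXiv:1706.09276.

[S2] G. Szabó, *The uniqueness theorem for Kasparov theory*, arXiv:2601.23029.

[Sch] C. Schafhauser, *Subalgebras of simple AF-algebras*, Ann. of Math. 192 (2020).

[TW] A. Toms, W. Winter, *Strongly self-absorbing C\*-algebras*, Trans. Amer. Math. Soc. 359 (2007).

[X1] *A classification theorem for amenable, strongly outer actions*, arXiv:2612.11494.

[X2] *The classification of flows on II$_1$ factors and Connes' bicentralizer problem*, arXiv:2609.11462.
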